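# Explicit restricted isometries and optimal Pauli sampling for low-rank matrix recovery

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct, without randomness, a linear map on $n\times n$ matrices that has the restricted isometry property (RIP) of rank $k$ and uses $O(k^2n^{3/2}\log^2 n)$ measurements. To our knowledge it is the first explicit rank-RIP map with $o(n^2)$ measurements. Its measurements are Pauli observables, as in quantum state tomography. A second explicit family, of only $kn^{1+o(1)}$ Pauli observables, satisfies a robust null space property. For both families, nuclear norm minimization and iteratively reweighted least squares recover every matrix of rank at most $k$. We also settle the corresponding random problem: $\Theta(kn\log n\log(n/k))$ independent Pauli observables are necessary and sufficient for the RIP, and for uniform recovery by any method.

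## 1. Introduction

An $n\times n$ matrix of rank $k$ depends on about $2kn$ parameters, so one may hope to determine it from far fewer than $n^2$ linear measurements. Nuclear norm minimization does this efficiently when the measurement map nearly preserves the Frobenius norm of all low-rank matrices [26]. Fornasier, Rauhut and Ward [13] proved that their iteratively reweighted least squares algorithm, IRLS-M, converges under the same hypothesis.

The maps known to satisfy this hypothesis are random, and no efficient way of checking a given draw is known. For the Pauli measurements that motivate much of the theory, the number of random draws required has also remained undetermined.

### 1.1. Contribution of this paper

We call a construction *explicit* if a deterministic polynomial-time algorithm produces it. We prove three results.

1. An explicit family of $O(k^2n^{3/2}\log^2n)$ Pauli observables has the RIP of rank $k$ (Theorem 2.1).
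2. An explicit family of $kn\,2^{O((\log\log n)^3)}$ Pauli observables allows stable and robust recovery of all matrices of rank at most $k$ (Theorem 2.2). This is optimal up to a factor $n^{o(1)}$, for every $k$.
3. For independent random Pauli observables, the threshold for the RIP and for uniform recovery has order exactly $kn\log n\log(n/k)$ (Theorem 2.3).

The first bound is subquadratic for $k\ll n^{1/4}/\log n$. We do not obtain an explicit RIP map with $kn^{1+o(1)}$ measurements, and that problem remains open.

### 1.2. Low-rank matrix recovery and quantum state tomography

Let $\mathscr S:M_{n\times p}\to\mathbb C^m$ be linear. Given data $\mathscr M$ with $\|\mathscr S(X)-\mathscr M\|_2\le\varepsilon$, one estimates $X$ by solving

$$\min_Z\|Z\|_*\quad\text{subject to}\quad\|\mathscr S(Z)-\mathscr M\|_2\le\varepsilon. \tag{1.1}$$

In quantum state tomography $n=p=2^\ell$, the matrix $X$ is the state of $\ell$ qubits, and a measurement is the expectation $\operatorname{Tr}(PX)$ of a tensor product $P$ of Pauli matrices [16]. One would like a single short list of observables that works for all low-rank states.

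### 1.3. Theoretical results

**Definition 1.1** ([26]). The restricted isometry constant $\delta_k(\mathscr S)$ is the least $\delta$ such that

$$\big|\,\|\mathscr S(X)\|_2^2-\|X\|_F^2\,\big|\le\delta\|X\|_F^2\qquad\text{whenever }\operatorname{rank}X\le k .$$

**1. Random maps.** Gaussian maps have small $\delta_k$ with $O(kn)$ measurements [8]. A fixed matrix can be recovered from $O(kn\log^2n)$ random Pauli observables [16, 15]. Liu [22] proved the RIP for $O(kn\log^6n)$ of them, which is the bound recorded in the recent survey [24].

**2. Deterministic maps.** Forbes and Shpilka [12] gave $4kn$ explicit measurements and an algebraic decoder for exact data, and left stability open. Foucart [14, Section 6] describes as wide open the deterministic construction, with $n^\lambda k^\mu\ll n^2$ measurements, of maps satisfying the variant of the RIP in which the measurements carry the $\ell_1$-norm. For sparse vectors, explicit RIP matrices beyond the square-root bottleneck were found in [5], and recently with sparsity $m^{2/3-o(1)}$ by Kümmerle and Mixon [21].

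## 2. Notation and Preliminaries

### 2.1. Notation

We write $\sigma_1(X)\ge\sigma_2(X)\ge\dots$ for the singular values, and $\|X\|_*$, $\|X\|_F$, $\|X\|_{op}$ for the nuclear, Frobenius and operator norms. We set $\langle X,Y\rangle=\operatorname{Tr}(XY^*)$ and $\rho_k(X)_*=\sum_{i>k}\sigma_i(X)$. The symbol $\log$ has base 2, and $C$ denotes absolute constants. Unless stated otherwise, $n=2^\ell$ with $\ell\ge2$, and $1\le k\le n$.

Let $V=\mathbb F_2^\ell\times\mathbb F_2^\ell$, with the symplectic form $[(a,b),(a',b')]=a\cdot b'+a'\cdot b$. Orthogonal complements $L^\perp$ refer to this form. The Pauli observables $P_w$, $w\in V$, are Hermitian unitary $n\times n$ matrices with

$$P_0=I,\qquad P_wP_z=(-1)^{[w,z]}P_zP_w,\qquad \operatorname{Tr}(P_wP_z)=n\,\mathbf 1_{w=z}.$$

Moreover, $P_wP_z$ is a unimodular multiple of $P_{w+z}$.

For a multiset $\Omega$ in $V$, define

$$\mathscr S_\Omega(X)=\sqrt{\frac n{|\Omega|}}\,\big(\operatorname{Tr}(P_wX)\big)_{w\in\Omega},\qquad \widehat\Omega(z)=\frac1{|\Omega|}\sum_{w\in\Omega}(-1)^{[w,z]} .$$

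Sums and unions of multisets keep multiplicities. In particular, $\widehat{\Omega+\Omega'}=\widehat\Omega\,\widehat{\Omega'}$. We have

$$\mathscr S_\Omega^*\mathscr S_\Omega(X)=\sum_{z\in V}\widehat\Omega(z)\,P_zXP_z , \tag{2.1}$$

since both sides multiply $P_w$ by $n^2/|\Omega|$ times the multiplicity of $w$. Hermitian matrices have real measurements, so

$$\|\mathscr S_\Omega(X_1+iX_2)\|_2^2=\|\mathscr S_\Omega(X_1)\|_2^2+\|\mathscr S_\Omega(X_2)\|_2^2\qquad(X_1,X_2\text{ Hermitian}). \tag{2.2}$$

We use two standard explicit objects.

* **Small-bias sets** [1]. For $0<\beta\le1$ there is a multiset $B(\beta)$ in $V$ with $|\widehat{B(\beta)}(z)|\le\beta$ for all $z\neq0$. Its size is a power of two and is at most $(4\ell/\beta)^2$.
* **Weak designs** [25]. For integers $t,h\ge1$ there are $t$-element sets $S_1,\dots,S_h\subset\{1,\dots,d\}$, with $d\le t^2(1+2\log h)$, such that
$$\sum_{j<i}2^{|S_i\cap S_j|}\le h\qquad\text{for all }i. \tag{2.3}$$
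The Appendix contains a proof. For $h=0$ we take $d=0$.

### 2.2. Motivation and formulation of the constructions

The term $z=0$ in (2.1) is $X$, so we want the other terms to have little effect on low-rank matrices. Small bias alone does not achieve this. For a unit vector $x$,

$$\|\mathscr S_\Omega(xx^*)\|_2^2=1+\sum_{z\ne0}\widehat\Omega(z)(x^*P_zx)^2,\qquad \sum_{z\neq0}(x^*P_zx)^2=n-1 . \tag{2.4}$$

An estimate by absolute values therefore asks for bias $O(1/n)$. By Parseval's identity this forces $|\Omega|$ to have order $n^2$.

However, the weights in (2.4) are nonnegative. An upper estimate only needs $\widehat\Omega(z)\le1/n$, and large negative values do no harm. An elliptic quadric has this property with fewer than $n^{3/2}$ points. Averaging over a few of its translates then gives a two-sided estimate.

> **Construction I.** The input is $k$ and $\delta\in(0,1)$.
>
> Suppose that $\ell$ is even, and put $Q=\sqrt n$. Let $\operatorname{tr}:\mathbb F_Q\to\mathbb F_2$ be the field trace. Using a basis of $\mathbb F_Q$ and its trace-dual basis, identify $V$ with $\mathbb F_Q^4$ so that
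> $$[w,z]=\operatorname{tr}b(w,z),\qquad b(w,z)=w_1z_2+w_2z_1+w_3z_4+w_4z_3 .$$
> Choose $\alpha$ such that $T^2+T+\alpha$ is irreducible over $\mathbb F_Q$, and set
> $$q(w)=w_1w_2+w_3^2+w_3w_4+\alpha w_4^2,\qquad\Gamma=\{w\ne0:q(w)=0\}.$$
> Output $\Omega=\Gamma+B(\delta/(3k))$.
>
> If $\ell$ is odd, construct $\Omega'$ for $\ell-1$ qubits and output $\Omega'\times\mathbb F_2^2$.

For the second construction, note that $\widehat{L^\perp}=\mathbf 1_L$ for a subspace $L\subset V$. Suppose that the images of an $s$-dimensional subspace of $\mathbb C^n$ under the $P_z$, $z\in L$, are nearly orthogonal. Then the corresponding terms of (2.1) cannot accumulate in operator norm. There is room for about $n/s$ such images, which corresponds to $|L^\perp|\approx sn$ measurements. We build a short list of subspaces $L$, most of which have this property for any given subspace of $\mathbb C^n$.

> **Construction II.** The input is $k$. Put
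> $$R=256k,\qquad J=\ell+1,\qquad\theta=\frac1{32J},\qquad\beta_0=\frac{\theta^2}{8\ell^2}.$$
> List the elements of $B(\beta_0)$ as $(a_x)_{x\in\{0,1\}^t}$. For each $s\in\{1,2,4,\dots\}$ with $s\le\min\{R,n\}$:
>
> 1. Let $h=\max\{0,\lfloor\log(\beta_0n/s)\rfloor\}$, and take a weak design $S_1,\dots,S_h\subset\{1,\dots,d\}$.
> 2. For $y\in\{0,1\}^d$, put $v_i(y)=a_{y|_{S_i}}$. Let $L_y$ be the span of $v_1(y),\dots,v_h(y)$ if these vectors are independent, and a fixed $h$-dimensional subspace otherwise.
> 3. Put $\beta_s=\frac12\sqrt{s/(RJ)}$ and $\Omega_s=\bigcup_y\big(L_y^\perp+B(\beta_s)\big)$.
>
> The sizes $|\Omega_s|$ are powers of two. Repeat each $\Omega_s$ until it is as large as the largest one, and output the union $\Omega$.

### 2.3. Recovery results

**Theorem 2.1** (Explicit RIP). *Construction I satisfies*

$$|\Omega|\le C\delta^{-2}k^2n^{3/2}\log^2n\qquad\text{and}\qquad\delta_k(\mathscr S_\Omega)\le\delta .$$

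*For arbitrary integers $k\le n\le p$, there is an explicit map on $M_{n\times p}$ with $\delta_k\le\delta$ and at most $C\delta^{-2}k^2p\sqrt n\log^2(2n)$ measurements.*

**Theorem 2.2** (Explicit, nearly optimal Pauli sampling). *Construction II satisfies $|\Omega|\le kn\,2^{C(\log\log n)^3}$, and for every $H\in M_{n\times n}$,*

$$\|H\|_F\le\frac{\|H\|_*}{4\sqrt k}+3\sqrt{\log(2n)}\,\|\mathscr S_\Omega(H)\|_2 . \tag{2.5}$$

*Consequently, whenever $\|\mathscr S_\Omega(X)-\mathscr M\|_2\le\varepsilon$, every solution $\bar X$ of (1.1) satisfies*

$$\|X-\bar X\|_F\le\frac{\rho_k(X)_*}{\sqrt k}+12\sqrt{\log(2n)}\;\varepsilon . \tag{2.6}$$

**Theorem 2.3** (Random Pauli sampling). *Let $k\le n/2$, and let $\Omega$ consist of $m$ independent uniform elements of $V$.*

*(i) For $\delta,\xi\in(0,1)$, we have $\delta_k(\mathscr S_\Omega)\le\delta$ with probability at least $1-\xi$, provided that*

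$$m\ge C_\delta\,kn\big(\log n\,\log(n/k)+\log(1/\xi)\big).$$

*Here $C_\delta$ depends only on $\delta$.*

*(ii) If $m\le\frac1{60}kn\log n\,\log(n/k)$, then with probability at least $1-Cn^{-1/8}$ two quantum states of rank at most $k$, with orthogonal ranges, have identical measurements.*

Corollary 5.5 below deduces the convergence of IRLS-M for these measurement maps.

## 3. Computational Considerations

Construction I runs in time polynomial in $n$ and $1/\delta$, since the field $\mathbb F_Q$, the element $\alpha$ and the set $\Gamma$ can all be found by enumeration. In Construction II we have $t=O(\log\ell)$ and $d=O(\log^3\ell)$. Hence the design and all the subspaces $L_y$ can be listed in time polynomial in $n$.

All $n^2$ Pauli coefficients of a matrix are obtained from $n$ fast Walsh–Hadamard transforms. Thus $\mathscr S_\Omega^*\mathscr S_\Omega$ can be applied in $O(n^2\log n)$ operations. Repeated elements of $\Omega$ act only as weights. We have not optimized the constants, and those of Construction II are large.

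## 4. Analysis of Construction I

Until the proof of Theorem 2.1, we assume that $\ell$ is even.

### 4.1. Basic properties of the quadric

The first lemma is the classical two-weight property of the elliptic quadric [7].

**Lemma 4.1.** *We have $|\Gamma|=(Q-1)(Q^2+1)\le n^{3/2}$, and*

$$\widehat\Gamma(z)=\frac1{n+1}-\frac n{|\Gamma|}\mathbf 1_\Gamma(z)\qquad(z\ne0).$$

*Proof.* Let $\psi(a)=(-1)^{\operatorname{tr}a}$, and let $\lambda\in\mathbb F_Q\setminus\{0\}$. Then $\sum_{w_1,w_2}\psi(\lambda w_1w_2)=Q$.

The form $w_3^2+w_3w_4+\alpha w_4^2$ is the norm of $\mathbb F_{Q^2}$ over $\mathbb F_Q$. It takes the value zero once and each other value $Q+1$ times, so its character sum is $1-(Q+1)=-Q$. Therefore $\sum_w\psi(\lambda q(w))=-Q^2$.

Since $\lambda q(w+z/\lambda)=\lambda q(w)+b(w,z)+q(z)/\lambda$, it follows that

$$\sum_w\psi\big(\lambda q(w)+b(w,z)\big)=-Q^2\,\psi(q(z)/\lambda).$$

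Using $\mathbf 1_{q(w)=0}=Q^{-1}\sum_{\lambda\in\mathbb F_Q}\psi(\lambda q(w))$, we obtain

$$\sum_{w:\,q(w)=0}(-1)^{[w,z]}=Q^3\,\mathbf 1_{z=0}-Q^2\,\mathbf 1_{q(z)=0}+Q .$$

Subtract the term $w=0$. The case $z=0$ gives $|\Gamma|$, and division by $|\Gamma|$ gives the formula for $z\ne0$. $\square$

The negative Fourier coefficients of $\Gamma$ lie on $\Gamma$ itself. This leads to an exact identity.

**Lemma 4.2.** *For all unit vectors $x,y\in\mathbb C^n$,*

$$\|\mathscr S_\Gamma(xx^*)\|_2^2=\frac n{n+1}\qquad\text{and}\qquad\sum_{z\ne0}|\widehat\Gamma(z)|\,|x^*P_zy|^2\le3 .$$

*Proof.* By definition,

$$a:=\|\mathscr S_\Gamma(xx^*)\|_2^2=\frac n{|\Gamma|}\sum_{z\in\Gamma}(x^*P_zx)^2 .$$

Substituting Lemma 4.1 into (2.4) gives $a=1+\frac{n-1}{n+1}-a$. This proves the identity.

By the spectral theorem and the triangle inequality, $\|\mathscr S_\Gamma(X)\|_2\le\|X\|_*$ for Hermitian $X$. Write $yx^*=X_1+iX_2$ with $X_1,X_2$ Hermitian. Both have nuclear norm at most one, so (2.2) gives $\|\mathscr S_\Gamma(yx^*)\|_2^2\le2$. Parseval's identity gives $\sum_z|x^*P_zy|^2=n$. Hence Lemma 4.1 yields

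$$\sum_{z\ne0}|\widehat\Gamma(z)|\,|x^*P_zy|^2\le\frac n{n+1}+\|\mathscr S_\Gamma(yx^*)\|_2^2\le3 .\qquad\square$$

### 4.2. Restricted isometry property

**Proposition 4.3.** *If $\Omega=\Gamma+B(\beta)$, then for all $X,Y\in M_{n\times n}$,*

$$\big|\langle\mathscr S_\Omega(X),\mathscr S_\Omega(Y)\rangle-\langle X,Y\rangle\big|\le3\beta\,\|X\|_*\|Y\|_* .$$

*Proof.* By the singular value decomposition, it suffices to treat $X=uv^*$ and $Y=xy^*$ with unit vectors $u,v,x,y$. By (2.1), the left side is then

$$\Big|\sum_{z\ne0}\widehat{B(\beta)}(z)\,\widehat\Gamma(z)\,(x^*P_zu)(v^*P_zy)\Big|\le\beta\sum_{z\ne0}|\widehat\Gamma(z)|\,|x^*P_zu|\,|v^*P_zy| .$$

The Cauchy–Schwarz inequality and Lemma 4.2 bound this by $3\beta$. $\square$

*Proof of Theorem 2.1.* For even $\ell$, take $\beta=\delta/(3k)$ in Proposition 4.3, and use $\|X\|_*^2\le k\|X\|_F^2$ for matrices of rank at most $k$. This gives $\delta_k\le\delta$, with $|\Omega|\le n^{3/2}(12k\ell/\delta)^2$.

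The remaining cases follow by splitting into blocks. Every submatrix of a matrix of rank at most $k$ has rank at most $k$, and the squared Frobenius norms of the blocks add. Applying a map with $\delta_k\le\delta$ to each block therefore preserves this bound.

For odd $\ell$, formula (2.1) shows that $\mathscr S_\Omega^*\mathscr S_\Omega$ acts as $\mathscr S_{\Omega'}^*\mathscr S_{\Omega'}$ on each of the four blocks indexed by the last qubit. This proves the first assertion.

For $M_{n\times p}$, let $N$ be the least power of four with $N\ge\max\{n,4\}$. Pad with zeros and use $\lceil p/N\rceil$ blocks of size $N\times N$. Since $N\le4n$, we have $\lceil p/N\rceil N^{3/2}\le10p\sqrt n$. $\square$

**Remark 4.4.** Indyk [19] embeds $\ell_2^m$ explicitly into $\ell_1^{m^{1+o(1)}}$ with distortion $1+o(1)$. Composing this embedding with Theorem 2.1 gives the $\ell_1$-variant of the RIP with $k^2n^{3/2+o(1)}$ measurements. This answers the question in [14] for unrestricted measurement matrices.

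**Remark 4.5.** The bound $\delta_1(\mathscr S_\Omega)\le\delta$ is equivalent to

$$\Big\|\frac1{|\Omega|}\sum_{w\in\Omega}P_wDP_w-\frac In\Big\|_{op}\le\frac\delta n\qquad\text{for all states }D .$$

Thus Theorem 2.1 also gives explicit randomizing maps in the operator-norm sense of [18], with $O(\delta^{-2}n^{3/2}\log^2n)$ unitaries. The explicit maps of [2] randomize in the weaker trace-norm sense.

## 5. Analysis of Construction II

### 5.1. Nearly orthogonal translates

For $Z\in M_{n\times s}$ and a subspace $L\subset V$, let $Z_L$ be the $n\times s|L|$ matrix formed by placing the blocks $P_zZ$, $z\in L$, side by side. For $U\in M_{n\times s}$ with orthonormal columns, define

$$\Delta_U(L)=\frac{\|U_L^*U_L-I\|_*}{s|L|},\qquad\Theta_U(L,v)=\frac{\|U_L^*P_vU_L\|_*}{s|L|}.$$

Since $\operatorname{Tr}(U_L^*U_L)=s|L|$, we have $\Delta_U(L)\le2$. Also $\Delta_U(\{0\})=0$.

**Lemma 5.1.** *The following properties hold.*

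*(i) If $v\notin L$, then $\Delta_U(L+\mathbb F_2v)\le\Delta_U(L)+\Theta_U(L,v)$. If $v\in L$, then $\Theta_U(L,v)=1$.*

*(ii) If $L\subset L'$, then $\Theta_U(L,v)\le\Theta_U(L',v)$.*

*(iii) If $v$ is uniform on $B(\beta)$, then $\mathbb E\,\Theta_U(L,v)\le(\beta+s|L|/n)^{1/2}$.*

*Proof.* Both quantities are unchanged when the columns of $U_L$ are permuted or multiplied by unimodular scalars.

(i) If $v\notin L$, then $U_{L+\mathbb F_2v}$ equals $[U_L,\,P_vU_L]$ up to these operations. Its Gram matrix minus the identity has two diagonal blocks $U_L^*U_L-I$ and two off-diagonal blocks $U_L^*P_vU_L$. The triangle inequality gives the claim. If $v\in L$, then $P_vU_L=U_LO$ for a unitary $O$, so $\|U_L^*P_vU_L\|_*=s|L|$.

(ii) Up to the same operations, $U_{L'}$ consists of the blocks $P_aU_L$, where $a$ runs over representatives of $L'/L$. The corresponding diagonal blocks of $U_{L'}^*P_vU_{L'}$ are $\pm U_L^*P_vU_L$. Deleting the off-diagonal blocks does not increase the nuclear norm.

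(iii) Put $T=U_LU_L^*$ and $r=s|L|$, so that $\operatorname{Tr}T=r$ and $\operatorname{rank}T\le r$. Polar decomposition and Hölder's inequality with exponents $4,2,4$ give

$$\|U_L^*P_vU_L\|_*^2=\|T^{1/2}P_vT^{1/2}\|_*^2\le r\,\|T^{1/4}P_vT^{1/4}\|_F^2=r\operatorname{Tr}(T^{1/2}P_vT^{1/2}P_v).$$

Expanding $T^{1/2}$ in the Pauli basis, we find

$$\mathbb E\operatorname{Tr}(T^{1/2}P_vT^{1/2}P_v)=\frac1n\sum_z\widehat{B(\beta)}(z)\operatorname{Tr}(P_zT^{1/2})^2\le\frac{(\operatorname{Tr}T^{1/2})^2}n+\beta r\le\frac{r^2}n+\beta r .$$

Hence $\mathbb E\,\Theta_U(L,v)^2\le r/n+\beta$, which implies (iii). $\square$

**Proposition 5.2.** *Fix a value of $s$ in Construction II, and let $y$ be uniform on $\{0,1\}^d$. For every $U\in M_{n\times s}$ with orthonormal columns, $\mathbb E\,\Delta_U(L_y)\le\theta$.*

*Proof.* The case $h=0$ is trivial. Otherwise $s2^h/n\le\beta_0$ and $h\le\ell$. Let $E_i$ be the span of $v_1(y),\dots,v_i(y)$. We claim that

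$$\Delta_U(L_y)\le2\sum_{i=1}^h\Theta_U(E_{i-1},v_i).$$

If the $v_i$ are independent, this follows by iterating Lemma 5.1(i). If they are dependent, one summand equals one, while the left side is at most two.

Fix $i$ and condition on the bits of $y$ outside $S_i$. The vector $v_i$ is still uniform on $B(\beta_0)$. Each $v_j$ with $j<i$ now takes at most $2^{|S_i\cap S_j|}$ values. By (2.3), all these values together span a subspace $E$ of dimension at most $h$. This subspace depends only on the conditioned bits and always contains $E_{i-1}$.

By Lemma 5.1(ii) and (iii), the conditional mean of $\Theta_U(E_{i-1},v_i)$ is at most $\sqrt{2\beta_0}$. Therefore $\mathbb E\,\Delta_U(L_y)\le2\ell\sqrt{2\beta_0}=\theta$. $\square$

**Lemma 5.3.** *For every $U$ and $L$ as above, there is $U'\in M_{n\times s}$ with*

$$\|U'\|_{op}\le1,\qquad\|U'_L\|_{op}\le\sqrt2,\qquad\|U-U'\|_F^2\le2s\,\Delta_U(L).$$

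*Proof.* The matrix $T=U_LU_L^*=\sum_{z\in L}P_zUU^*P_z$ commutes with every $P_z$, $z\in L$. So does its spectral projection $\Pi$ onto the eigenvalues at most two. Set $U'=\Pi U$. Then $U'_L=\Pi U_L$, and the first two bounds follow.

The nonzero eigenvalues $\lambda$ of $T$ are those of $U_L^*U_L$. Hence

$$|L|\,\|U-U'\|_F^2=\operatorname{Tr}\big((I-\Pi)T\big)=\sum_{\lambda>2}\lambda\le2\sum_{\lambda>2}(\lambda-1)\le2\|U_L^*U_L-I\|_* .\qquad\square$$

### 5.2. Null space property

**Lemma 5.4.** *For every $s$ in Construction II and every $H\in M_{n\times n}$,*

$$\sqrt s\,\sigma_s(H)\le\frac1{\sqrt J}\Big(\frac{\|H\|_F}2+\frac{\|H\|_*}{\sqrt R}\Big)+\sqrt2\,\|\mathscr S_{\Omega_s}(H)\|_2 .$$

*Proof.* Let $U,W\in M_{n\times s}$ contain the first $s$ left and right singular vectors of $H$. Then $s\,\sigma_s(H)\le\langle H,UW^*\rangle$.

Fix $y$, put $L=L_y$, and let $\mathscr S_y$ be the map associated with $L^\perp+B(\beta_s)$. Take $U',W'$ from Lemma 5.3 and set $X=U'W'^*$. Then $\|X\|_*\le s$ and

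$$\|UW^*-X\|_F\le\sqrt{2s\Delta_U(L)}+\sqrt{2s\Delta_W(L)} . \tag{5.1}$$

By (2.1),

$$\mathscr S_y^*\mathscr S_y(X)=U'_L\,\operatorname{diag}\big(\widehat{B(\beta_s)}(z)\,I_s\big)_{z\in L}\,(W'_L)^* .$$

The block $z=0$ contributes $X$. Consequently

$$\|\mathscr S_y^*\mathscr S_y(X)-X\|_{op}\le2\beta_s,\qquad\|\mathscr S_y^*\mathscr S_y(X)\|_{op}\le2 .$$

The second bound gives $\|\mathscr S_y(X)\|_2^2\le2\|X\|_*\le2s$. Since

$$\langle H,X\rangle=\langle H,X-\mathscr S_y^*\mathscr S_y(X)\rangle+\langle\mathscr S_y(H),\mathscr S_y(X)\rangle,$$

we conclude that

$$s\,\sigma_s(H)\le\|UW^*-X\|_F\,\|H\|_F+2\beta_s\|H\|_*+\sqrt{2s}\,\|\mathscr S_y(H)\|_2 .$$

Now average over $y$. By Proposition 5.2, the mean of the right side of (5.1) is at most $2\sqrt{2s\theta}=\frac12\sqrt{s/J}$. The multisets $L_y^\perp+B(\beta_s)$ have equal size, so $\mathbb E\|\mathscr S_y(H)\|_2^2=\|\mathscr S_{\Omega_s}(H)\|_2^2$. Inserting the value of $\beta_s$ and dividing by $\sqrt s$ completes the proof. $\square$

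*Proof of Theorem 2.2.* For each $s$ we have $2^h\ge\beta_0n/(2s)$. Therefore

$$|\Omega_s|\le2^d\cdot\frac{2ns}{\beta_0}\cdot\frac{64\,\ell^2RJ}s\le kn\,2^{C\log^3\ell}.$$

There are at most $J$ values of $s$, which gives the bound on $|\Omega|$.

Repeating a multiset does not change the norm of its measurement vector. Hence $\sum_s\|\mathscr S_{\Omega_s}(H)\|_2^2\le J\|\mathscr S_\Omega(H)\|_2^2$. Grouping the singular values into the ranges $s\le i<2s$ gives

$$\sum_{i\le R}\sigma_i(H)^2\le\sum_ss\,\sigma_s(H)^2,\qquad\text{while}\qquad\sum_{i>R}\sigma_i(H)^2\le\frac{\|H\|_*^2}R .$$

Lemma 5.4 and Minkowski's inequality now yield

$$\|H\|_F\le\frac12\|H\|_F+\frac{2\|H\|_*}{\sqrt R}+\sqrt{2J}\,\|\mathscr S_\Omega(H)\|_2 .$$

Since $R=256k$, this proves (2.5).

For (2.6), put $H=\bar X-X$. Then $\|\mathscr S_\Omega(H)\|_2\le2\varepsilon$. Minimality of $\bar X$ and Mirsky's inequality give

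$$\|X\|_*\ge\|X+H\|_*\ge\sum_{i\le k}\big(\sigma_i(X)-\sigma_i(H)\big)+\sum_{i>k}\big(\sigma_i(H)-\sigma_i(X)\big).$$

It follows that $\|H\|_*\le2\sqrt k\,\|H\|_F+2\rho_k(X)_*$. Substituting this into (2.5) gives (2.6). $\square$

### 5.3. Convergence of IRLS-M

A map has the *strong rank null space property* (SRNSP) of order $K$ with constant $\eta$ if the following holds [13]. For every nonzero $H$ in its kernel and every $Z$ of rank at most $K$, one can write $H=H_1+H_2$ with

$$\operatorname{rank}H_1\le2K,\quad\langle H_1,H_2\rangle=0,\quad ZH_2^*=0,\quad Z^*H_2=0,\quad\|H_1\|_*\le\eta\|H_2\|_* .$$

We use two results of [13].

* If $\delta_{4K}<\sqrt2-1$, then the SRNSP of order $K$ holds with $\eta=\sqrt2\,\delta_{4K}/(1-\delta_{3K})$ (Proposition 6.8).
* Suppose that a surjective map has the SRNSP of order $K$ with $\eta<1-2/(K-2)$, and that $k<K-2\eta/(1-\eta)$. Then IRLS-M with parameters $K$ and $\gamma=1/n$ recovers every matrix of rank at most $k$ from its exact measurements (Theorem 6.11).

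**Corollary 5.5.** *Let $K=k+5\le n/8$. Suppose that $\delta_{4K}(\mathscr S_\Omega)\le1/6$, as provided by Theorem 2.1 or 2.3, or that $\Omega$ is given by Construction II with input $2K$. Then for every $X$ of rank at most $k$, IRLS-M with parameters $K$ and $\gamma=1/n$, applied to the distinct measurements of $X$ in $\Omega$, converges to $X$.*

*Proof.* Deleting repetitions makes the map surjective and preserves its kernel. It therefore suffices to prove the SRNSP with $\eta=1/3$. In the first case this follows from $\sqrt2/5<1/3$.

In the second case, let $\Pi_1,\Pi_2$ project onto the column and row spaces of $Z$. Set $H_2=(I-\Pi_1)H(I-\Pi_2)$ and $H_1=H-H_2$. The rank and orthogonality conditions hold. By (2.5),

$$\|H_1\|_*\le\sqrt{2K}\,\|H\|_F\le\tfrac14\big(\|H_1\|_*+\|H_2\|_*\big),$$

so $\|H_1\|_*\le\frac13\|H_2\|_*$. $\square$

Linear convergence rates for IRLS variants under a null space property were recently proved in [20].

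## 6. Analysis of Random Pauli Measurements

For a function on $V$, we write $\mathbb E_V$ and $\mathbb E_\Omega$ for its averages over $V$ and $\Omega$.

### 6.1. The upper bound

Put $r=2k$ and $\Lambda=\ln(4n/k)$. By (2.2), it suffices to treat Hermitian matrices $X$ with $\operatorname{rank}X\le r$ and $\|X\|_F=1$. For such $X$, let $f(w)=r^{-1/2}\operatorname{Tr}(P_wX)$. Then

$$|f|\le1,\qquad\mathbb E_Vf^2=\frac1{rn},\qquad\|\mathscr S_\Omega(X)\|_2^2=rn\,\mathbb E_\Omega f^2 .$$

Let $A_w=P_w\oplus(-P_w)$. For a Hermitian $2n\times2n$ matrix $G$, define

$$g_G(w)=\operatorname{Tr}(A_we^G)/\operatorname{Tr}e^G .$$

**Lemma 6.1.** *There are matrices $G_1,G_2,\dots$, where $G_j$ is a sum of $N_j$ terms $\pm2^{-i}A_w$ with $1\le i\le j$, such that*

$$\|f-g_{G_j}\|_\infty\le2^{-j}\qquad\text{and}\qquad\sum_{j\ge1}4^{-j}N_j\le3\Lambda .$$

*Proof.* Let $X_\pm$ be the positive and negative parts of $X$. Since $\|X\|_*\le\sqrt r$, there is $c\in[0,1/(2n)]$ for which $D=r^{-1/2}(X_+\oplus X_-)+cI$ has trace one. Then $f(w)=\operatorname{Tr}(A_wD)$ and $\|D\|_F\le2/\sqrt r$.

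The relative entropy of $D$ with respect to $e^G/\operatorname{Tr}e^G$ is

$$\Phi(G)=\operatorname{Tr}(D\ln D)-\operatorname{Tr}(DG)+\ln\operatorname{Tr}e^G\ \ge0 .$$

Jensen's inequality gives $\Phi(0)\le\ln(2n\operatorname{Tr}D^2)\le\Lambda$. The Golden–Thompson inequality and Hoeffding's lemma give, for real $u$,

$$\Phi(G+uA_w)\le\Phi(G)-u\big(f(w)-g_G(w)\big)+u^2/2 .$$

Start with $G=0$ and run stages $j=1,2,\dots$, without resetting $G$. In stage $j$, as long as some $w$ has $|f(w)-g_G(w)|>2^{-j}$, add $\pm2^{-j}A_w$ to $G$, with the sign of $f(w)-g_G(w)$.

Each such step lowers $\Phi$ by at least $4^{-j}/2$. Hence stage $j$ ends after a finite number $T_j$ of steps, and $\sum_j4^{-j}T_j\le2\Lambda$. Let $G_j$ be the matrix at the end of stage $j$. Then $N_j=T_1+\dots+T_j$, and

$$\sum_j4^{-j}N_j=\tfrac43\sum_j4^{-j}T_j\le3\Lambda .\qquad\square$$

*Proof of Theorem 2.3(i).* Put $\tau=\delta/8$. Let $b$ and $i_0$ be the least integers with $43\cdot2^{-b}\le\tau$ and $4^{-i_0}\le\tau/(rn)$, and put $j_0=i_0+b$. Define

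$$\phi_i(x)=\min\{x^2,4^{-i}\}-\min\{x^2,4^{-i-1}\},\qquad F=\sum_{i=0}^{i_0-1}\phi_i(g_{G_{i+b}}).$$

*Approximation.* The function $\phi_i$ takes values in $[0,4^{-i}]$, is $2^{1-i}$-Lipschitz, and vanishes for $|x|\le2^{-i-1}$. Thus $\phi_i(f)-\phi_i(g_{G_{i+b}})$ vanishes where $|f|\le2^{-i-2}$, and elsewhere has modulus at most $2^{1-b}4^{-i}$. Summing over the indices with $4^{-i}<16f^2$ gives at most $43\cdot2^{-b}f^2$. Also, $\sum_{i<i_0}\phi_i(f)$ differs from $f^2$ by at most $4^{-i_0}$. Therefore, pointwise,

$$|F-f^2|\le\tau f^2+\frac\tau{rn}. \tag{6.1}$$

*Concentration.* Let $\mathcal G_N$ be the set of functions $g_G$ for which $G$ is a sum of $N$ terms $\pm2^{-j}A_w$ with $1\le j\le j_0$. This set does not depend on $X$, and it has at most $(2j_0n^2)^N$ elements. Put

$$x_N=(N+1)\ln(4j_0n^2)+\ln(1/\xi).$$

For fixed $i$ and $g\in\mathcal G_N$, Bernstein's inequality shows that

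$$|\mathbb E_\Omega\phi_i(g)-\mathbb E_V\phi_i(g)|\le\tau\,\mathbb E_V\phi_i(g)+\frac{2\cdot4^{-i}x_N}{\tau m} \tag{6.2}$$

fails with probability at most $2e^{-x_N}$. These probabilities sum to at most $\xi$ over all $i<i_0$, $N\ge0$ and $g\in\mathcal G_N$.

*Conclusion.* Suppose that all the inequalities (6.2) hold. For every $X$, summing them and using Lemma 6.1 gives

$$|\mathbb E_\Omega F-\mathbb E_VF|\le\tau\,\mathbb E_VF+\frac2{\tau m}\Big((3\cdot4^b\Lambda+2)\ln(4j_0n^2)+2\ln(1/\xi)\Big).$$

For large enough $C_\delta$, the last term is at most $\tau/(rn)$. By (6.1), $|rn\,\mathbb E_VF-1|\le2\tau$, so $rn\,|\mathbb E_\Omega F-\mathbb E_VF|\le3\tau$.

Put $a=\|\mathscr S_\Omega(X)\|_2^2$. Averaging (6.1) over $\Omega$ gives $|rn\,\mathbb E_\Omega F-a|\le\tau a+\tau$. Altogether $|a-1|\le\tau a+6\tau$, and hence $|a-1|\le7\tau/(1-\tau)\le\delta$. $\square$

### 6.2. The lower bound

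*Proof of Theorem 2.3(ii).* Let $s=\lceil\log(n/k)\rceil$, so that $1\le s\le\ell$. A subspace of $V$ is *isotropic* if the symplectic form vanishes on it.

Suppose that an $s$-dimensional isotropic subspace $E$, with basis $w_1,\dots,w_s$, contains no nonzero element of $\Omega$. The projections

$$\Pi_\pm=\frac{I\pm P_{w_1}}2\prod_{j=2}^s\frac{I+P_{w_j}}2$$

have orthogonal ranges and rank $n2^{-s}\le k$. Their difference lies in the span of the $P_w$ with $w\in E\setminus\{0\}$, so it is in the kernel of $\mathscr S_\Omega$. Normalizing them gives the required states. It remains to show that the number $Z$ of such subspaces $E$ is positive with high probability.

Put $a_i=(2^i-1)/n^2$ and $\pi_i=(1-a_i)^m$. A given $E$ is counted by $Z$ with probability $\pi_s$. Two subspaces meeting in dimension $i$ are both counted with probability $(1-2a_s+a_i)^m$. This is at most $\pi_s^2/\pi_i$, because $(1-2a_s+a_i)(1-a_i)\le(1-a_s)^2$.

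Let $p_i$ be the probability that two independent uniform $s$-dimensional isotropic subspaces meet in dimension $i$. Chebyshev's inequality gives

$$\mathbb P(Z=0)\le\sum_{i=1}^sp_i\big(\pi_i^{-1}-1\big). \tag{6.3}$$

The first subspace has at most $4\cdot2^{i(s-i)}$ subspaces of dimension $i$. The symplectic group is transitive on ordered independent isotropic $i$-tuples, so each of these lies in the second subspace with probability

$$\prod_{j=0}^{i-1}\frac{2^s-2^j}{2^{2\ell-j}-2^j}\le2^{i(s-2\ell)+i^2/2}.$$

Hence

$$p_i\le4\cdot2^{-e_i},\qquad e_i:=2i(\ell-s)+i^2/2 .$$

The assumption on $m$ and the bound $2^s<2n/k$ give

$$\pi_i^{-1}\le\exp(2m2^i/n^2)\le\exp\big(\ell s\,2^{i-s}/15\big). \tag{6.4}$$

For integers $1\le i\le s$ we have $s2^{-s}\le i2^{-i}$ and $s^22^{-s}\le\frac94i^22^{-i}$. Therefore

$$\ell s\,2^{i-s}\le(\ell-s)i+\tfrac94i^2\le\tfrac92e_i ,$$

and (6.4) implies $\pi_i^{-1}\le2^{e_i/2}$.

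If $i>s-\ell/2$, then $e_i\ge i\ell/4$, so the $i$th term of (6.3) is at most $4n^{-i/8}$. By (6.4), the terms with $i\le s-\ell/2$ together contribute at most $\exp(\ell^2/\sqrt n)-1$. Thus $\mathbb P(Z=0)\le Cn^{-1/8}$. $\square$

### 6.3. Discussion of related work

The character sum in Lemma 4.1 is classical [7], and averaging Pauli operators over a small-bias set is due to Ambainis and Smith [2]. The new steps in Theorem 2.1 are Lemma 4.2 and its use in Proposition 4.3. The exponent $3/2$ also appears in the vector result of Kümmerle and Mixon [21].

The proof of Proposition 5.2 adapts the hybrid argument of Nisan and Wigderson [23] and Trevisan [27], with the designs of [25]. It is an operator version of the fact that Trevisan's extractor withstands quantum side information [10]. Extractors were used for explicit norm embeddings in [19, 11], and linear condensers for deterministic Walsh–Hadamard sampling of sparse vectors in [9].

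In Theorem 2.3(i), the decomposition into levels follows Haviv and Regev [17], and the update of $G$ is the matrix exponentiated gradient step [28]. We take the idea of charging all accuracy levels to a single potential from the work of Burstein, Iosevich and Krause on vectors [6], who trace it to earlier work. The second-moment argument for Theorem 2.3(ii) is modeled on the lower bound of [4] for Walsh matrices, with isotropic subspaces in place of arbitrary ones.

## 7. Appendix

### 7.1. Weak designs

Divide $1,\dots,h$ into consecutive batches. When $r$ indices remain, the next batch receives $\lceil r/3\rceil$ of them. There are at most $1+2\log h$ batches. Give each batch its own $t\times t$ grid, and let each of its sets contain one point from each row of that grid.

For a uniformly random set $S$ of this form and a fixed $S_j$ in the same batch,

$$\mathbb E\,2^{|S\cap S_j|}=(1+1/t)^t<3 .$$

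Searching the $t^t$ candidates therefore finds a set $S_i$ for which the earlier sets of its batch contribute at most $3(\lceil r/3\rceil-1)\le r$ to (2.3). The sets of earlier batches are disjoint from $S_i$ and contribute $h-r$. This proves (2.3).

### 7.2. Standard inequalities

Besides Hölder's inequality and the pinching inequality for Schatten norms, we used Mirsky's inequality

$$\sum_i|\sigma_i(X)-\sigma_i(Y)|\le\|X-Y\|_*$$

and the Golden–Thompson inequality $\operatorname{Tr}e^{G+A}\le\operatorname{Tr}(e^Ge^A)$ for Hermitian $G,A$. All of these can be found in [3].

Hoeffding's lemma states that $\mathbb Ee^{uY}\le e^{u\mathbb EY+u^2/2}$ if $|Y|\le1$. Bernstein's inequality states that the mean of $m$ independent copies of $Y\in[0,a]$ differs from $\mathbb EY$ by at most

$$\sqrt{2ax\,\mathbb EY/m}+2ax/(3m),$$

except with probability $2e^{-x}$. The arithmetic–geometric mean inequality then gives (6.2).
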